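\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Sp}{\mathbb{S}}

\title{Sublinear volume bounds for embedded minimal hypersurfaces in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a closed embedded minimal surface $M^2\subset\Sp^3$ of genus $g\geq2$, we prove
$$
\Vol(M^2)\leq C\,\frac{g}{\log g},
$$
where $C$ is an absolute constant. This improves the order of the linear bound of Choi-Wang and Yang-Yau. As an application, the average of the squared length $S$ of the second fundamental form tends to infinity with the genus, and its values form a discrete set. In every dimension $n$, we bound $\Vol(M^n)/\Vol(\Sp^n)$ by the average of $(S/n)^{p/2}$, $p\geq3$, with constants independent of $n$. These results come from one inequality: if the volume is large, then the curvature is at least a fixed multiple of the normalized volume on a set of large capacity.
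\end{abstract}

\maketitle

\section{Introduction}
In 1983, Choi and Wang \cite{CW} showed that \emph{the first positive Laplace eigenvalue of a closed embedded minimal hypersurface $M^n\subset\Sp^{n+1}$ satisfies $\lambda_1\geq n/2$.} For a surface of genus $g$ in $\Sp^3$, this and the inequality of Yang and Yau \cite{YY} give
\begin{equation}\label{linear}
\Vol(M^2)\leq 8\pi(g+1).
\end{equation}
The bound (\ref{linear}) is a basic ingredient of the compactness theorem of Choi and Schoen \cite{CS}. Better eigenvalue inequalities lower the constant, but this method cannot lower the order. Indeed, every large genus carries metrics with $\lambda_1\Vol\geq cg$ (see \cite{Mir}), while $\lambda_1\leq2$ on a minimal surface in $\Sp^3$.

Much more is known about volumes from below. Cheng, Li and Yau \cite{CLY} found a gap above the volume of the equator. Ge and Li \cite{GL,GL2} obtained gaps in terms of multiplicity, codimension and the squared length $S=|A|^2$ of the second fundamental form. The Solomon-Yau conjecture, that a Clifford hypersurface has the least volume after the equator, was proved by Marques and Neves \cite{MN} for $n=2$, and in all dimensions in a recent preprint of OpenAI \cite{OAI}. For progress in higher codimension, see Wang and Xie \cite{WX}.

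The estimates of \cite{GL} show how curvature forces volume. Here we ask the converse question.

\begin{prob}\label{problem}
How large can the volume of a closed embedded minimal hypersurface in $\Sp^{n+1}$ be, given the average size of its curvature?
\end{prob}

Bounds in terms of $\max|A|$ follow from the rolling theorem of Howard \cite{How}; see also \cite{DSS}. Averages are harder to use, since curvature may concentrate in small necks. For $n=2$, Problem \ref{problem} is the problem of comparing area with genus, because the Gauss-Bonnet formula gives
\begin{equation}\label{GB}
\overline S:=\frac{1}{\Vol(M^2)}\int_M S=2+\frac{8\pi(g-1)}{\Vol(M^2)}.
\end{equation}
Thus (\ref{linear}) leaves open whether $\overline S$ can stay bounded while the area tends to infinity. Our first result shows that it cannot. To our knowledge, it is the first area bound that is sublinear in the genus.

\begin{thm}\label{thm surface}
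Let $M^2$ be a closed embedded minimal surface of genus $g\geq1$ in $\Sp^3$. Then
$$
\Vol(M^2)\,\log\left(10^{-7}\,\Vol(M^2)\right)\leq 26\pi(g-1).
$$
In particular, if $g\geq2$, then
$$
\Vol(M^2)\leq\max\left\{10^7\sqrt g,\ \frac{52\pi g}{\log g}\right\}\leq 10^7\frac{g}{\log g}.
$$
\end{thm}

Chern's conjecture predicts that the constant values of $S$ on closed minimal hypersurfaces of a given dimension form a discrete set. For embedded surfaces, we obtain discreteness of the averages, without assuming that $S$ is constant.

\begin{cor}\label{cor discrete}
A closed embedded minimal surface of genus $g\geq2$ in $\Sp^3$ satisfies $\overline S\geq 2+10^{-6}\log g$. For every $L>0$, the closed embedded minimal surfaces in $\Sp^3$ with $\overline S\leq L$ form a smoothly compact set, on which $\overline S$ takes finitely many values.
\end{cor}

\begin{cor}\label{cor index}
Let $M^2$ be a closed embedded minimal surface of genus $g\geq2$ in $\Sp^3$, with Morse index $I$. Then $\Vol(M^2)\leq C\,I/\log I$ for an absolute constant $C$.
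\end{cor}

In all dimensions, we have the following answer to Problem \ref{problem}.

\begin{thm}\label{thm Lp}
Let $M^n$ $(n\geq2)$ be a closed embedded minimal hypersurface in $\Sp^{n+1}$. For every $p\geq3$,
$$
\frac{\Vol(M^n)}{\Vol(\Sp^n)}\leq 504\left(1+\frac{14}{\Vol(M^n)}\int_M\Big(\frac Sn\Big)^{p/2}\right)^{\frac1{p-2}}.
$$
\end{thm}

\begin{cor}\label{cor total}
For $n\geq3$, there is a constant $C(n)$ such that every closed embedded minimal hypersurface in $\Sp^{n+1}$ satisfies
$$
\Vol(M^n)\leq C(n)\left(1+\int_M|A|^n\right)^{\frac1{n-1}}.
$$
\end{cor}

Both theorems are deduced from the next inequality.

\begin{thm}\label{thm main}
Let $M^n$ $(n\geq2)$ be a closed embedded minimal hypersurface in $\Sp^{n+1}$ and let $\Lambda\geq\sqrt n$. If $f:M\to[0,1]$ is Lipschitz and vanishes on $\{|A|\geq\Lambda\}$, then
\begin{equation}\label{main}
\int_M f^2\leq\frac3n\int_M|\nabla f|^2+126\,\frac{\Lambda}{\sqrt n}\,\Vol(\Sp^n).
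\end{equation}
\end{thm}

\begin{rem}
Embeddedness is essential: the immersed minimal tori of Lawson \cite{Law} have $\overline S=2$ and unbounded area. We do not determine the optimal order in Theorem \ref{thm surface}. The known lower bound that we use for comparison is $\sqrt g$ (see Remark \ref{rem Lawson}). We also leave open whether $\overline S$ alone bounds the volume when $n\geq3$.
\end{rem}

The proof uses a two-point function, as in the work of Andrews \cite{And} and Brendle \cite{Bre13,Bre15}. The closest earlier estimate is the inequality $\Delta\log\mu\geq n-S$ for the curvature $\mu$ of the largest tangent balls disjoint from $M$. It is proved in \cite{OAI}, where related work of Nifa is also credited, and it gives Perdomo's inequality $\int_M(S-n)\geq0$. The term $S$ prevents its use for an upper volume bound. We replace the tangent ball at $x$ by a tangent ellipsoid whose osculating sphere at the opposite vertex is centered at $x$. This removes the term $S$ wherever another sheet of $M$ is close to $x$. The resulting inequality is a quantitative form of a familiar principle: nearby disjoint minimal sheets are almost stable, which positive Ricci curvature forbids on large sets (cf. \cite{CKM,CS,Fra}).

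In Section \ref{sect2} we derive the differential inequality for the two-point function. Section \ref{sect3} contains the proofs of Theorems \ref{thm main} and \ref{thm Lp} and of Corollary \ref{cor total}. In Section \ref{sect4} we treat surfaces and prove Theorem \ref{thm surface} and its corollaries.

\section{The two-point function for minimal hypersurfaces in spheres}\label{sect2}
Throughout, $M^n\subset\Sp^{n+1}\subset\mathbb R^{n+2}$ is a closed embedded minimal hypersurface with $n\geq2$. We write $x$ for its position vector, $\nu$ for a unit normal field and $A=-d\nu$ for the shape operator. The following identities are standard.

\begin{prop}\label{prop basic}\cite{Sim,Tak}
We have
$$
\Delta x=-nx,\qquad\Delta\nu=-S\nu,\qquad\tfrac12\Delta S=|\nabla A|^2+S(n-S).
$$
On $\{A\neq0\}$, one has $\Delta|A|\geq(n-S)|A|$. If $n=2$, then $\Delta\log|A|=2-S$ on this set.
\end{prop}

The last two assertions follow from Simons' identity and $|\nabla A|^2\geq|\nabla|A||^2$, which becomes the equality $|\nabla A|^2=2|\nabla|A||^2$ when $n=2$.

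For distinct points $x,y\in M$, put $r=|y-x|$ and $h=\langle\nu(x),y\rangle$. Since $h=\langle\nu(x),y-x\rangle$, we have $|h|\leq r$. Define
\begin{equation}\label{def t}
k(x)=\sup_{y\in M\setminus\{x\}}\frac{2|h|}{r^2+h^2},\qquad t(x)=\frac1{k(x)}.
\end{equation}

\begin{lem}\label{lem continuity}
The function $k$ is finite and continuous. If $k(x)>|A|(x)$, then the supremum in $(\ref{def t})$ is attained.
\end{lem}

\begin{proof}
Since $M$ is compact and embedded, every pair with small $r$ has the form $y=\exp_x(sv)$ with $|v|=1$ and $s$ small. For such pairs, uniformly in $x$ and $v$,
$$
h=\tfrac12s^2\langle Av,v\rangle+O(s^3),\qquad r^2=s^2+O(s^4).
$$
So the quotient in (\ref{def t}) equals $|\langle Av,v\rangle|+O(s)$. It follows that $k$ is finite, that $k(x)\geq|\langle Av,v\rangle|$ for all unit $v\in T_xM$, and that the supremum is attained when $k(x)>|A|(x)$.

Holding $y$ fixed shows that $k$ is lower semicontinuous. Let $x_j\to x$, and let $y_j$ be almost maximizing for $x_j$. Along a subsequence, either $y_j\to y\neq x$, or the quotients tend to $|\langle Av,v\rangle|$ for a unit vector $v\in T_xM$. In both cases their limit is at most $k(x)$. Hence $k$ is also upper semicontinuous.
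\end{proof}

Thus $t:M\to(0,\infty]$ is continuous. The main estimate is the following.

\begin{prop}\label{prop barrier}
Suppose that $x\in M$ satisfies
$$
t(x)\leq\frac1{10},\qquad t(x)\,|A|(x)\leq\frac1{50}.
$$
Then there is a smooth function $\bar t$ near $x$ such that $\bar t\geq t$, $\bar t(x)=t(x)$ and
$$
\Delta\sqrt{\bar t}\leq-\frac n3\sqrt{\bar t}\qquad\text{at }x.
$$
\end{prop}

\begin{proof}
By Lemma \ref{lem continuity}, the supremum defining $k(x)$ is attained at some $y\neq x$. After changing the sign of $\nu$ if necessary, we may assume $h>0$. We abbreviate $t=t(x)$, $\nu=\nu(x)$ and $A=A(x)$. Then $2th=r^2+h^2$, so $h\leq r\leq t\leq\frac1{10}$. Define $u\geq0$ and $\gamma$ by
$$
t=(1+u)h,\qquad r^2=(1+2u)h^2,\qquad\gamma=\langle x,y\rangle=1-\frac{r^2}2,
$$
where the first two equations are equivalent. Choose an orthonormal basis $e_1,\dots,e_n$ of $T_xM$ and $q\geq0$ such that
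$$
y=\gamma x+h\nu+hq\,e_1.
$$
From $|y|=1$ and $r^2\leq2th$, we obtain
\begin{equation}\label{qu}
q^2=2u-\frac{r^4}{4h^2},\qquad q^2\leq2u\leq q^2+t^2.
\end{equation}

\medskip
\noindent\textbf{Step 1. The tangent space at $y$.}
The function
$$
y'\longmapsto|y'-x|^2+\langle\nu,y'\rangle^2-2t\langle\nu,y'\rangle
$$
is nonnegative on $M$ and vanishes at $y$. Therefore
\begin{equation}\label{first order}
y-x-uh\nu\perp T_yM.
\end{equation}
So $T_yM$ is orthogonal to $y$ and to $v=x+uh\nu$. In the oriented orthonormal basis $(x,\nu,e_1)$, the cross product of these two vectors is $v\times y=hF$, where
$$
F=uhq\,x-q\,\nu+(1-u\gamma)\,e_1.
$$
Since $\langle v,y\rangle=\gamma+uh^2=1-h^2/2$, we have $h^2|F|^2=1+u^2h^2-(1-h^2/2)^2$. Thus $D:=|F|$ satisfies
\begin{equation}\label{D}
D^2=1+u^2-\frac{h^2}4,\qquad\frac{399}{400}(1+u^2)\leq D^2\leq1+u^2.
\end{equation}
In particular $v$ and $y$ are independent, and $T_yM$ is their orthogonal complement. Hence
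$$
f_1=F/D,\qquad f_i=e_i\quad(i\geq2)
$$
is an orthonormal basis of $T_yM$. Put $c=\langle e_1,f_1\rangle=(1-u\gamma)/D$ and $A_{11}=\langle Ae_1,e_1\rangle$. Since $A$ is trace-free,
\begin{equation}\label{frames}
\sum_i|f_i-e_i|^2=2-2c,\qquad\sum_i\langle Ae_i,f_i\rangle=(c-1)A_{11}.
\end{equation}

\medskip
\noindent\textbf{Step 2. The function $\bar t$.}
To the point $x'=\exp_x(\sum s_ie_i)$ we associate $y'=\exp_y(\sum s_if_i)$, using the exponential maps of $M$. Then $r=|y'-x'|$ and $h=\langle\nu(x'),y'\rangle$ become smooth positive functions of $x'$ near $x$. Define $\bar t$ by
\begin{equation}\label{tbar}
h\,\bar t=\frac{r^2+h^2}2.
\end{equation}
By (\ref{def t}), $\bar t$ is an upper bound for the function $t$ near $x$, with equality at $x$. All derivatives below are evaluated at $x$. Proposition \ref{prop basic}, applied at both $x$ and $y$, and (\ref{frames}) give
\begin{align*}
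e_i(r^2/2)&=\langle y-x,f_i-e_i\rangle,& \Delta(r^2/2)&=2-2c-nr^2,\\
e_i(h)&=\langle\nu,f_i\rangle-\langle Ae_i,y\rangle,& \Delta h&=-(S+n)h-2(c-1)A_{11}.
\end{align*}
Differentiating (\ref{tbar}) once and using (\ref{first order}), we get
\begin{equation}\label{gradients}
\nabla h=-q\Big(\frac{e_1}D+hAe_1\Big),\qquad\nabla\bar t=-q\,(e_1-uhAe_1).
\end{equation}
Differentiating twice gives
$$
h\Delta\bar t=\Delta(r^2/2)+|\nabla h|^2-2\langle\nabla\bar t,\nabla h\rangle-uh\,\Delta h.
$$
Since $-nr^2+nuh^2=-nht$, this reads
\begin{equation}\label{laplacian}
h\Delta\bar t=-nht+B+E,
\end{equation}
where
\begin{align*}
B&=2-2c-\frac{2q^2}D+\frac{q^2}{D^2},\\
E&=uh^2S+2uh(c-1)A_{11}+2q^2h\Big(\frac{1+u}D-1\Big)A_{11}+q^2h^2(1+2u)|Ae_1|^2.
\end{align*}

\medskip
\noindent\textbf{Step 3. Estimate of $B$.}
Put $m=c+q^2/D$. By (\ref{qu}) and $r^2=(1+2u)h^2$,
$$
Dm=1-u\gamma+q^2=1+u-\frac{r^2}4>0.
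$$
Squaring and using (\ref{D}), we find
$$
D^2(m^2-1)=2u-\frac{(1+u)r^2}2+\frac{r^4}{16}+\frac{h^2}4=\Big(1-\frac{h^2}4\Big)q^2.
$$
Hence $m\geq1$ and $m-1\leq\frac12(m^2-1)\leq q^2/(2D^2)$. Using $q^2\leq2u$,
$$
B=2-2m+\frac{q^2}{D^2}=(m-1)^2+\frac{h^2q^2}{4D^2}\leq q^2\Big(\frac{u}{2D^4}+\frac{h^2}{4D^2}\Big).
$$
We have $u\leq\frac12(1+u^2)$, $1+u\leq\frac54(1+u^2)$ and $h^2\leq\frac1{100}$. With (\ref{D}), these give
\begin{equation}\label{B}
B\leq\left[\frac5{16}\Big(\frac{400}{399}\Big)^2+\frac1{320}\cdot\frac{400}{399}\right]\frac{q^2}{1+u}\leq\frac13\,\frac{q^2}{1+u}.
\end{equation}

\medskip
\noindent\textbf{Step 4. Estimate of $E$.}
Let $\varepsilon=\frac1{50}$, so that $h|A|\leq\varepsilon/(1+u)$. We have $|c-1|\leq2$, and (\ref{D}) gives $0\leq\frac{1+u}D-1\leq\frac12$. The four terms of $E$ are therefore bounded by
$$
\frac{\varepsilon^2u}{1+u},\qquad\frac{4\varepsilon u}{1+u},\qquad\frac{\varepsilon q^2}{1+u},\qquad\frac{2\varepsilon^2q^2}{1+u},
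$$
respectively. By (\ref{qu}), $u\leq\frac12(q^2+t^2)$, and so
\begin{equation}\label{E}
E\leq\frac1{15}\,\frac{q^2+t^2}{1+u}.
\end{equation}

Now substitute (\ref{B}) and (\ref{E}) into (\ref{laplacian}) and divide by $h=t/(1+u)$. By (\ref{gradients}), $|\nabla\bar t|\geq(1-\varepsilon)q$. We obtain
$$
\Delta\bar t\leq-\Big(n-\frac1{15}\Big)t+\frac{2q^2}{5t}\leq-\frac{2n}3\,t+\frac{|\nabla\bar t|^2}{2t}.
$$
Since $\Delta\sqrt{\bar t}=\frac1{2\sqrt t}\big(\Delta\bar t-\frac{|\nabla\bar t|^2}{2t}\big)$ at $x$, the proposition follows.
\end{proof}

\section{The volume bound for closed minimal hypersurfaces}\label{sect3}
Fix $\Lambda\geq\sqrt n$ and set
$$
U=\{|A|<\Lambda\},\qquad\tau=\frac1{50\Lambda}<\frac1{10}.
$$
We split $U$ according to the size of $t$. Where $t$ is small, Proposition \ref{prop barrier} supplies a positive supersolution. The passage from a supersolution to an integral inequality is classical (cf. \cite{FS}); we give the argument because $t$ need not be smooth.

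\begin{lem}\label{lem thin}
If $f\geq0$ is Lipschitz on $M$ and vanishes outside $U$, then
$$
\frac n3\int_{\{t<\tau\}}f^2\leq\int_M|\nabla f|^2.
$$
\end{lem}

\begin{proof}
Replacing $f$ by $(f-\delta)_+$ and letting $\delta\to0$, we may assume that $f$ has compact support in $U$. Choose an open set $\Omega$ with smooth, possibly empty, boundary such that ${\rm supp}f\subset\Omega$ and $\overline\Omega\subset U$. Let $\chi:M\to[0,1]$ be smooth and supported in $\{t<\tau\}$.

The function $W=\sqrt{\min\{t,\tau\}}$ is positive and continuous. At each $x\in U$, there is a smooth function $\overline W\geq W$ near $x$ with
$$
\overline W(x)=W(x),\qquad\Delta\overline W(x)\leq-\frac n3\chi(x)W(x).
$$
Indeed, if $t(x)<\tau$, take $\overline W=\sqrt{\bar t}$ from Proposition \ref{prop barrier}. Otherwise $\chi(x)=0$, and we take $\overline W=\sqrt\tau$.

Let $\sigma$ be the lowest Dirichlet eigenvalue of $-\Delta-\frac n3\chi$ on a component of $\Omega$, with eigenfunction $\phi>0$. The ratio $\phi/W$ attains its maximum $a>0$ at an interior point $x$. Then $a\overline W-\phi$ has a local minimum zero at $x$. At this point,
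$$
-\frac n3\chi\phi-\sigma\phi=\Delta\phi\leq a\Delta\overline W\leq-\frac n3\chi\phi.
$$
Hence $\sigma\geq0$, and so $\frac n3\int_M\chi f^2\leq\int_M|\nabla f|^2$. Let $\chi$ increase to the characteristic function of $\{t<\tau\}$.
\end{proof}

Where $t$ is large, the normal segments of $M$ are long and disjoint, and this limits the volume.

\begin{lem}\label{lem thick}
The set $Y=U\cap\{t\geq\tau\}$ satisfies
$$
\Vol(Y)\leq126\,\frac{\Lambda}{\sqrt n}\,\Vol(\Sp^n).
$$
\end{lem}

\begin{proof}
For $x\in Y$ and $y\in M\setminus\{x\}$, (\ref{def t}) and $|h|\leq r$ give
$$
|\langle\nu(x),y\rangle|\leq\frac{r^2}\tau=\frac2\tau\big(1-\langle x,y\rangle\big).
$$
For $|z|<\tau/2$, it follows that $\langle x+z\nu(x),y\rangle<1=\langle x+z\nu(x),x\rangle$. So $x$ is the unique point of $M$ nearest to
$$
\Phi(x,z)=\frac{x+z\nu(x)}{\sqrt{1+z^2}}\in\Sp^{n+1}.
$$
Therefore $\Phi$ is injective on $Y\times(-\tau/2,\tau/2)$. Its Jacobian is
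$$
J=(1+z^2)^{-\frac{n+2}2}\prod_i(1-z\kappa_i),
$$
where the $\kappa_i$ are the principal curvatures. On this set, $|z\kappa_i|\leq|z|\Lambda\leq\frac1{100}$. Using $\log(1-s)\geq-s-s^2$ for $|s|\leq\frac12$, together with $\sum\kappa_i=0$ and $\frac{n+2}2\leq n\leq\Lambda^2$, we get
$$
J\geq e^{-2z^2\Lambda^2}\geq e^{-1/5000}.
$$
Consequently,
$$
e^{-1/5000}\,\tau\,\Vol(Y)\leq\Vol(\Sp^{n+1})=\Vol(\Sp^n)\int_{-\pi/2}^{\pi/2}\cos^ns\,ds\leq\sqrt{\frac{2\pi}n}\,\Vol(\Sp^n),
$$
where we used $\cos s\leq e^{-s^2/2}$. Finally, $50\sqrt{2\pi}\,e^{1/5000}<126$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm main}}]
Since $0\leq f\leq1$ and $f$ vanishes outside $U$,
$$
\int_Mf^2\leq\int_{\{t<\tau\}}f^2+\Vol(Y).
$$
Apply Lemma \ref{lem thin} and Lemma \ref{lem thick}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm Lp}}]
Write $V=\Vol(M^n)$ and $\Theta=V/\Vol(\Sp^n)$. We may assume $\Theta\geq252$. Take $\Lambda=\sqrt n\,\Theta/252$, so that the last term of (\ref{main}) equals $V/2$. Put
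$$
\psi=\min\Big\{\Big(|A|-\frac\Lambda2\Big)_+,\ \frac\Lambda2\Big\},\qquad f=1-\frac{2\psi}\Lambda,\qquad Q=\int_{\{|A|>\Lambda/2\}}|A|^3.
$$
The Lipschitz function $\psi$ is supported where $|A|$ is smooth. By Proposition \ref{prop basic},
$$
\int_M|\nabla\psi|^2=\int_M\langle\nabla\psi,\nabla|A|\rangle\leq\int_M\psi\,(S-n)|A|\leq\frac\Lambda2\,Q.
$$
Hence $\int_M|\nabla f|^2\leq2Q/\Lambda$. Since $f=1$ on $\{|A|\leq\Lambda/2\}$, we also have $\int_Mf^2\geq V-(2/\Lambda)^3Q$. Theorem \ref{thm main} and $\Lambda^2\geq n$ now give
$$
\frac V2\leq\frac2\Lambda\Big(\frac3n+\frac4{\Lambda^2}\Big)Q\leq\frac7n\Big(\frac2\Lambda\Big)^{p-2}\int_M|A|^p.
$$
As $\Lambda/(2\sqrt n)=\Theta/504$, this is
$$
\Big(\frac\Theta{504}\Big)^{p-2}\leq\frac{14}V\int_M\Big(\frac Sn\Big)^{p/2},
$$
which proves the theorem.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor total}}]
Theorem \ref{thm Lp} with $p=n$ gives
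$$
V^{n-1}\leq C'(n)\Big(V+\int_M|A|^n\Big).
$$
Thus either $V^{n-2}\leq2C'(n)$, or $V^{n-1}\leq2C'(n)\int_M|A|^n$.
\end{proof}

\section{The area bound for closed minimal surfaces}\label{sect4}
In dimension two, the equation for $\log|A|$ allows a logarithmic cutoff. This lets us reach the exponent $p=2$.

\begin{thm}\label{thm exponential}
Let $M^2$ be a closed embedded minimal surface of genus $g\geq1$ in $\Sp^3$. Then
$$
\Vol(M^2)\leq8960\,\sqrt{\overline S}\;e^{3\overline S}.
$$
\end{thm}

\begin{proof}
Write $V=\Vol(M^2)$. By (\ref{GB}), $\overline S\geq2$. Set
$$
a=2\sqrt{\overline S},\qquad\Lambda=\frac V{4480}.
$$
We must show $\Lambda\leq a\,e^{3\overline S}$, so we may assume $\Lambda>a$. In particular, $\Lambda>\sqrt2$. Put
$$
L=\log\frac\Lambda a,\qquad\psi=\min\Big\{\Big(\log\frac{|A|}a\Big)_+,\ L\Big\},\qquad f=1-\frac\psi L,
$$
with $\psi=0$ at the zeros of $A$. Then $\psi$ is Lipschitz and is supported in $\{|A|\geq a\}$. By Proposition \ref{prop basic},
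$$
\int_M|\nabla\psi|^2=\int_M\langle\nabla\psi,\nabla\log|A|\rangle=\int_M\psi\,(S-2)\leq L\,V\,\overline S.
$$
Hence $\int_M|\nabla f|^2\leq V\overline S/L$. By Chebyshev's inequality, the set $\{|A|>a\}$ has area at most $V/4$, and so $\int_Mf^2\geq3V/4$. Since $126\cdot4\pi/\sqrt2<1120$, the last term of (\ref{main}) is at most $V/4$. Theorem \ref{thm main} gives
$$
\frac{3V}4\leq\frac32\cdot\frac{V\overline S}L+\frac V4,
$$
that is, $L\leq3\overline S$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm surface}}]
Since $\sqrt s\leq e^{s/4}$ for $s>0$, Theorem \ref{thm exponential} and (\ref{GB}) give
$$
V\leq8960\,e^{13\overline S/4}=8960\,e^{13/2}\exp\Big(\frac{26\pi(g-1)}V\Big)\leq10^7\exp\Big(\frac{26\pi(g-1)}V\Big).
$$
This is the first assertion. Let $g\geq2$. If $V>10^7\sqrt g$, then $\log(10^{-7}V)>\frac12\log g$, and hence $V\leq52\pi g/\log g$. The last inequality of the theorem follows from $\log g\leq\sqrt g$.
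\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor discrete}}]
For $g\geq2$, Theorem \ref{thm surface} and (\ref{GB}) give
$$
\overline S-2\geq\frac{8\pi(g-1)\log g}{10^7g}\geq10^{-6}\log g.
$$
So the condition $\overline S\leq L$ allows only finitely many genera. Choi and Schoen \cite{CS} proved that \emph{the closed embedded minimal surfaces of a fixed genus in $\Sp^3$ form a compact set in the smooth topology.} Since $\overline S$ is continuous in this topology, the set $\{\overline S\leq L\}$ is compact.

The round metric is real analytic. By the \L ojasiewicz-Simon inequality \cite[Theorem 3]{Simon}, \emph{all minimal normal graphs sufficiently $C^{2,\alpha}$-close to a given closed minimal surface have the same area.} Thus the area and the genus are locally constant on our compact set. By (\ref{GB}), $\overline S$ takes finitely many values there.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor index}}]
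Savo \cite{Savo} proved that \emph{a closed orientable minimal surface of genus $g\geq1$ in $\Sp^3$ has index $I\geq\frac g2+4$.} Hence $g\leq2I$ and $I\geq5$. The function $s/\log s$ attains its maximum on $[2,2I]$ at $s=2I$, so Theorem \ref{thm surface} gives the result.
\end{proof}

\begin{rem}\label{rem Lawson}
The order in Theorem \ref{thm surface} cannot be lowered below $\sqrt g$. Lawson's embedded surface $\xi_{m,m}$ \cite{Law} has genus $m^2$ and consists of $2(m+1)^2$ discs with disjoint interiors. Each disc spans a geodesic quadrilateral whose vertices lie alternately on two polar great circles, with the two vertices on each circle at distance $\pi/(m+1)$.

For $s\in[\pi/6,\pi/3]$, the torus at distance $s$ from the first circle meets the quadrilateral in four points at mutual distance at least $c/m$, where $c>0$ is absolute. For almost every such $s$, the intersection of this torus with the disc contains arcs joining these points in pairs. By the co-area formula, each disc has area at least $c'/m$. Therefore $\Vol(\xi_{m,m})\geq c'm=c'\sqrt g$.
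\end{rem}

These examples suggest a question that our argument does not settle.

\begin{prob}
Is there a constant $C$ such that every closed embedded minimal surface of genus $g\geq1$ in $\Sp^3$ satisfies $\Vol(M^2)\leq C\sqrt g$? More generally, is $\Vol(M^n)\leq C(n)(1+\overline S)$ for closed embedded minimal hypersurfaces in $\Sp^{n+1}$?
\end{prob}

\end{document}
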